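\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\Var{\operatorname{Var}}
\newcommand\rank{\operatorname{rank}}
\newcommand\bary{\operatorname{bar}}
\newcommand\cube{\{-1,1\}^n}
\newcommand\eps{{\varepsilon}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Talagrand's inequalities in Hadamard spaces]{Talagrand's influence and isoperimetric inequalities for maps into Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
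We use a discrete harmonic map heat flow to show that Talagrand's $L^1$--$L^2$ influence inequality holds, with an absolute constant and no loss in the logarithm, for maps from the Hamming cube to an arbitrary complete CAT(0) space. Thus every such space has Talagrand type $(2,\psi_{2,1})$, which answers a question of Cordero-Erausquin and Eskenazis. The same flow extends to these targets the dimension-free $L^p$ Poincar\'e inequalities for all $p \geq 1$, and the isoperimetric inequality of Eldan and Gross.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Talagrand type}

This paper concerns maps from the discrete cube into spaces of non-positive curvature. We show that several of the sharp inequalities for scalar functions on the cube remain true for such maps, however singular the target may be.

We first set up some notation. Give $\cube$ the uniform probability measure, and let $x^{(i)}$ be the point obtained from $x$ by changing the sign of its $i^{\operatorname{th}}$ coordinate. If $(X,d)$ is a metric space and $f: \cube \to X$, we write
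$$ |\partial_i f|(x) := \tfrac12 d(f(x), f(x^{(i)})), \qquad |\nabla f| := \Big(\sum_{i=1}^n |\partial_i f|^2\Big)^{1/2}$$
and
$$ \Var(f) := \inf_{z \in X} \E\, d(f,z)^2.$$
If $x,y$ are independent uniform points, then
$$ \Var(f) \leq \E\, d(f(x),f(y))^2 \leq 4 \Var(f).$$

For $X = \R$ one has the Poincar\'e inequality $\Var(f) \leq \sum_i \|\partial_i f\|_2^2$. Talagrand \cite{tal94}, strengthening the theorem of Kahn, Kalai and Linial \cite{kkl}, showed that the $i^{\operatorname{th}}$ term can be divided by $1 + \log(\|\partial_i f\|_2/\|\partial_i f\|_1)$ at the cost of an absolute constant. He also gave a stronger form in terms of the Orlicz norms
$$ \|g\|_{\psi} := \inf\{ c > 0: \E\, \psi(|g|/c) \leq 1 \}, \qquad \psi_{2,\delta}(t) := \frac{t^2}{\log^\delta(e+t)}.$$
Cordero-Erausquin and Eskenazis \cite{ce} turned this form into a bi-Lipschitz invariant. A metric space $X$ has \emph{Talagrand type $(2,\psi)$} if there is a constant $\tau$ such that
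$$ \E\, d(f(x),f(y))^2 \leq \tau^2 \sum_{i=1}^n \|\partial_i f\|_\psi^2$$
for all $n$ and all $f: \cube \to X$. The exponent $\delta = 0$ corresponds to Enflo type $2$, and $\delta = 1$ is the exponent of the real line. Building on the work of Ivanisvili, van Handel and Volberg \cite{ivv}, they obtained every exponent $\delta < 1$ for Banach spaces of Rademacher type $2$, for Gromov hyperbolic groups, and for simply connected manifolds of pinched negative curvature. They obtained $\delta = 1$ for $2$-uniformly smooth Banach spaces.

A \emph{Hadamard space} is a complete CAT(0) space. These spaces have Enflo type $2$, by an argument that goes back to Enflo \cite{enflo} (see \cite{ohta}). It was asked in \cite{ce} whether they all obey a Talagrand-type strengthening of this fact. To our knowledge no exponent $\delta>0$ was known in this generality. Our first result gives the endpoint.

\begin{theorem}[Influence inequality]\label{main} Let $X$ be a Hadamard space and let $f: \cube \to X$. Then
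\begin{equation}\label{l1l2}
\Var(f) \leq 4 \sum_{i=1}^n \frac{\|\partial_i f\|_2^2}{1 + \log( \|\partial_i f\|_2 / \|\partial_i f\|_1 )},
\end{equation}
where terms with $|\partial_i f| \equiv 0$ are omitted, and
\begin{equation}\label{orlicz}
\Var(f) \lesssim \sum_{i=1}^n \|\partial_i f\|_{\psi_{2,1}}^2.
\end{equation}
In particular $X$ has Talagrand type $(2,\psi_{2,1})$ with an absolute constant.
\end{theorem}

\begin{remark} The logarithm cannot be improved in any Hadamard space with more than one point, since such a space contains an interval, and the scalar inequality is sharp for the tribes function.
\end{remark}

\begin{remark} When $X$ is a Riemannian manifold, one can deduce Theorem \ref{main} from the Hilbert space case by composing $f$ with the logarithm map at its barycentre, a device due to Wang \cite{wang}. No reduction of this kind is available in general. Gromov \cite{gromov} and Kondo \cite{kondo} found Hadamard spaces containing bi-Lipschitz copies of expanders, so a Poincar\'e inequality can hold in Hilbert space and fail in a Hadamard space by an unbounded factor. See \cite{mn}, \cite{emn} for more on this phenomenon.
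\end{remark}

Here are some consequences. The first removes the loss in the exponent from the result of \cite{ce} on hyperbolic groups.

\begin{corollary}[Examples]\label{examples} \
\begin{itemize}
\item[(i)] Hyperbolic groups and mapping class groups of compact surfaces, with any word metric, have Talagrand type $(2,\psi_{2,1})$.
\item[(ii)] If $G$ is a finite connected graph of girth $g<\infty$, then the metric $\min(d_G,g)$ has Talagrand type $(2,\psi_{2,1})$ with an absolute constant.
\item[(iii)] Let $A$ be a map from $\cube$ to the matrices of some fixed size over a field, and let $r_i(x) := \rank(A(x) - A(x^{(i)}))$. Then
$$ \E \rank(A(x)-A(y)) \lesssim \sum_{i=1}^n \frac{\E\, r_i}{\log(e/\P(r_i \neq 0))}.$$
\item[(iv)] Let $\sim$ be an equivalence relation on $\cube$ with at least two classes, let $\varrho$ be the path metric of the quotient graph, and let $p_i := \P(x \not\sim x^{(i)})$. If the quotient embeds in a Hadamard space with distortion $D$, then
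$$ \E\, \varrho([x],[y])^2 \lesssim D^2 \sum_{i=1}^n \frac{p_i}{\log(e/p_i)}.$$
\end{itemize}
\end{corollary}

\subsection{A nonlinear Littlewood-Paley inequality}

To explain the method, consider first a real-valued function $f$. Let
$$ Lf(x) := \frac12 \sum_{i=1}^n (f(x) - f(x^{(i)}))$$
be the (non-negative) Laplacian of the cube, and let $f_s := e^{-sL} f$. Here the derivatives $\partial_i f(x) := \frac12 (f(x)-f(x^{(i)}))$ make sense with their signs, and
\begin{equation}\label{linear-lp}
\Var(f) = \int_0^\infty \sum_{i=1}^n \langle \partial_i f, \partial_i f_s \rangle\ ds.
\end{equation}
One also has the pointwise bound
\begin{equation}\label{linear-compar}
|\partial_i f_s| \leq e^{-s} e^{-sL} |\partial_i f|.
\end{equation}
Talagrand's inequality follows from these two facts and hypercontractivity; see for instance \cite{cl}.

For maps into $X$ we have no Fourier expansion and no linear semigroup. The same obstacle arises in the study of wave maps into hyperbolic space. There, Tao \cite{tao} uses the harmonic map heat flow of Eells and Sampson \cite{eells} as a nonlinear Littlewood-Paley resolution. Non-positive curvature makes the length of each derivative of the flow a subsolution of the \emph{scalar} heat equation, so that linear estimates can be applied to it, and \cite{tao} derives nonlinear Poincar\'e inequalities in this way. We carry this idea over to the cube. The flow we use is an iteration of barycentres, of the kind introduced by Jost \cite{jost} and Sturm \cite{sturm-semigroup}. It obeys an analogue of \eqref{linear-compar}, and Reshetnyak's quadrilateral inequality supplies a one-sided analogue of \eqref{linear-lp}. The outcome is the following bound.

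\begin{theorem}[Resolvent bound]\label{resolvent} Let $X$ be a Hadamard space and let $f: \cube \to X$. Then
$$ \Var(f) \leq 2 \sum_{i=1}^n \big\langle |\partial_i f|, (1+L)^{-1} |\partial_i f| \big\rangle.$$
\end{theorem}

The right-hand side involves only scalar functions, and Theorem \ref{main} follows by estimating it.

\subsection{Isoperimetric inequalities}

The flow also has a smoothing property, which lets us work with the first moment of $|\nabla f|$ in place of the second. For real-valued functions the next theorem is due to Talagrand \cite{tal93}. The case $p=2$ is equivalent to Enflo type $2$, and the main case is $p=1$.

\begin{theorem}[$L^p$ Poincar\'e inequality]\label{poincare} Let $X$ be a Hadamard space, let $f: \cube \to X$, and let $b$ be the barycentre of the distribution of $f$. Then for all $1 \leq p < \infty$ we have
$$ \| d(f,b) \|_p \lesssim_p \| \nabla f \|_p.$$
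\end{theorem}

For Boolean functions, Talagrand \cite{tal97} conjectured a common strengthening of the $L^1$ Poincar\'e inequality and the Kahn-Kalai-Linial theorem. It was proved by Eldan and Gross \cite{eg}, and shorter proofs have since been given in \cite{eklm}, \cite{iz}. It too holds for all Hadamard targets.

\begin{theorem}[Eldan-Gross inequality]\label{eldan} Let $X$ be a Hadamard space, and let $f: \cube \to X$ be a non-constant map taking values in a closed ball of radius $\rho$. Then
$$ \rho\, \E |\nabla f| \gtrsim \Var(f) \log^{1/2}\Big( e + \frac{\rho^2}{\sum_{i=1}^n \|\partial_i f\|_1^2} \Big).$$
\end{theorem}

The theorem of \cite{eg} is the case in which $X = \R$, $\rho = 1$, and $f$ takes the values $\pm 1$.

\subsection{Organisation of the paper}

Section \ref{notation-sec} collects the scalar estimates and the facts about Hadamard spaces that we need. In Section \ref{flow-sec} we define the flow and prove its comparison principle. In Section \ref{quant-sec} we prove the two quantitative estimates, which bound the distance travelled by the flow and the size of its gradient. Theorem \ref{resolvent}, Theorem \ref{main} and Corollary \ref{examples} are proved in Section \ref{main-sec}. Theorem \ref{poincare} is proved in Section \ref{poincare-sec}, and Theorem \ref{eldan} in Section \ref{eldan-sec}.

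\section{Notation and basic estimates}\label{notation-sec}

\subsection{Asymptotic notation}

We write $A \lesssim B$ or $B \gtrsim A$ if $A \leq CB$ for an absolute constant $C$, and $A \lesssim_p B$ if $C$ may depend on $p$. Implied constants never depend on $n$ or on $X$, except in Corollary \ref{examples}(i), where they depend on the group and its metric. Norms $\|\cdot\|_p$ and inner products are taken with respect to the uniform probability measure, and we abbreviate $\||\partial_i f|\|_p$ and $\||\nabla f|\|_p$ to $\|\partial_i f\|_p$ and $\|\nabla f\|_p$.

Adding a dummy coordinate changes none of the quantities in our theorems, so we assume throughout that $n \geq 2$.

\subsection{The linear heat equation}

The operator $L$ has eigenvalue $|S|$ on the Walsh function $\prod_{i \in S} x_i$. We use two standard results about real-valued functions $g$ on the cube. The first is the hypercontractive inequality of Bonami and Beckner \cite{bonami}, \cite{beckner},
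\begin{equation}\label{hyper}
\| e^{-sL} g \|_2 \leq \|g\|_{1+e^{-2s}} \qquad (s \geq 0).
\end{equation}
The second is the scalar case of Theorem \ref{poincare}, from \cite{tal93}:
\begin{equation}\label{scalar-poincare}
\| g - \E g \|_p \lesssim_p \|\nabla g\|_p \qquad (1 \leq p < \infty).
\end{equation}
For $1 \leq p \leq 2$, H\"older's inequality gives
\begin{equation}\label{holder}
\|g\|_p \leq \|g\|_1^{\theta} \|g\|_2^{1-\theta}, \qquad \theta = \theta(p) := \frac{2}{p}-1 \geq \frac{2-p}{2}.
\end{equation}

The estimates in the next lemma are known (compare \cite{tal94}, \cite{cl}, \cite{fs}). We include the short proofs.

\begin{lemma}[Scalar resolvent estimates]\label{scalar} For $g: \cube \to [0,\infty)$ write $R(g) := \langle g, (1+L)^{-1} g \rangle$.
\begin{itemize}
\item[(i)] If $g \not\equiv 0$, then $R(g) \leq 2 \|g\|_2^2 / (1 + \log(\|g\|_2/\|g\|_1))$.
\item[(ii)] We have $R(g) \lesssim \|g\|_{\psi_{2,1}}^2$.
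\item[(iii)] If $g_1,\ldots,g_n \geq 0$ obey $\sum_i \|g_i\|_2^2 \leq I$ and $\sum_i \|g_i\|_1^2 \leq e^{-\Lambda} I$ for some $I, \Lambda > 0$, then $\sum_i R(g_i) \leq 2I/\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof} By \eqref{hyper} and the substitution $p = 1+e^{-s}$,
\begin{equation}\label{rg}
R(g) = \int_0^\infty e^{-s} \| e^{-sL/2} g\|_2^2\ ds \leq \int_1^2 \|g\|_p^2\ dp.
\end{equation}

For (i), let $\lambda := \log(\|g\|_2/\|g\|_1) \geq 0$. By \eqref{holder} we have $\|g\|_p^2 \leq e^{-(2-p)\lambda} \|g\|_2^2$. The claim follows since $\int_0^1 e^{-r\lambda}\, dr \leq \min(1,1/\lambda) \leq 2/(1+\lambda)$.

For (iii), we use \eqref{holder} and then H\"older's inequality in $i$ to get
$$ \sum_i \|g_i\|_p^2 \leq (e^{-\Lambda} I)^\theta I^{1-\theta} \leq I e^{-(2-p)\Lambda/2},$$
and then integrate in $p$.

For (ii), we may assume that $\E\, \psi_{2,1}(g) \leq 1$. Let $\ell := \log(e+g)$, and let $\nu$ be the measure with density $1_{g>1} g^2/\ell$, which has mass at most $1$. Since $2/p = 1+\theta \geq 1$, Jensen's inequality gives
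$$ \| g 1_{g>1} \|_p^2 = \Big( \int g^{p-2} \ell\ d\nu \Big)^{2/p} \leq \int g^{-2\theta} \ell^{1+\theta}\ d\nu.$$
On the support of $\nu$ we have $g > 1$ and $\ell \leq 2g$. The last integrand is therefore at most $2 \ell g^{-(2-p)/2}$, whose integral over $1 \leq p \leq 2$ is at most $2\ell \min(1, 2/\log g) \lesssim 1$. As $\|g\|_p \leq 1 + \|g 1_{g>1}\|_p$, the claim follows from \eqref{rg}.
\end{proof}

\subsection{The geometry of Hadamard spaces}

From now on $X$ is a Hadamard space. The following facts can be found in \cite{sturm}.

Every finitely supported probability measure $\nu$ on $X$ has a \emph{barycentre} $\bary(\nu)$, the unique minimiser of $z \mapsto \int d(z,w)^2\, d\nu(w)$. It obeys the \emph{variance inequality}
\begin{equation}\label{variance}
d(z,\bary(\nu))^2 + \int d(\bary(\nu),w)^2\ d\nu(w) \leq \int d(z,w)^2\ d\nu(w)
\end{equation}
for all $z \in X$. Barycentres are \emph{contractive}: if $W,W'$ are random points of $X$ on a common probability space, with laws $\nu,\nu'$, then
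\begin{equation}\label{contract}
d(\bary(\nu),\bary(\nu')) \leq \E\, d(W,W').
\end{equation}
Any four points $u,u',v,v' \in X$ obey \emph{Reshetnyak's inequality}
\begin{equation}\label{reshetnyak}
d(u,v')^2 + d(u',v)^2 \leq d(u,v)^2 + d(u',v')^2 + 2 d(u,u') d(v,v').
\end{equation}
Finally, closed balls are convex, and the nearest point projection onto a closed convex set is $1$-Lipschitz.

For maps $f,u: \cube \to X$ we write
$$ \delta(f,u) := (\E\, d(f,u)^2)^{1/2}.$$
The triangle inequality gives
\begin{equation}\label{var-triangle}
\Var(f)^{1/2} \leq \delta(f,u) + \Var(u)^{1/2}.
\end{equation}

\section{The heat flow on the cube I. The comparison principle}\label{flow-sec}

For $x \in \cube$ let
$$ \mu_x := \frac12 \delta_x + \frac{1}{2n} \sum_{j=1}^n \delta_{x^{(j)}}.$$
This is the law of the point obtained from $x$ by choosing a coordinate at random and replacing it with a random sign. The associated averaging operator is $P := 1 - L/n$. We also need the damped operator
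$$ Q := P - \frac1n = 1 - \frac{1+L}{n}.$$
Since $n \geq 2$, the kernel of $Q$ is non-negative. It is bounded by the kernel of $P$, and has row and column sums $1-1/n$. In particular
\begin{equation}\label{neumann}
\sum_{k=0}^\infty Q^k = n (1+L)^{-1}.
\end{equation}

\begin{definition}[Heat flow] The \emph{heat flow} of $f: \cube \to X$ is the sequence of maps $f_k: \cube \to X$ given by $f_0 := f$ and
$$ f_{k+1}(x) := \bary( (f_k)_* \mu_x ).$$
\end{definition}

If $X = \R$ then $f_k = P^k f$, so $k$ steps correspond to the heat time $s = k/n$. In general the flow is nonlinear, but its derivatives are dominated by solutions of the linear equation.

\begin{proposition}[Comparison principle]\label{compar} For all $k \geq 0$, $1 \leq i \leq n$ and $z \in X$ we have the pointwise bounds
\begin{align}
d(f_{k+1},z) &\leq P\, d(f_k,z), \label{compar-0}\\
|\partial_i f_{k+1}| &\leq Q |\partial_i f_k|, \label{compar-1}\\
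|\nabla f_{k+1}| &\leq Q |\nabla f_k|, \label{compar-2}\\
|\nabla f_{k+1}|^2 &\leq P (|\nabla f_k|^2). \label{compar-3}
\end{align}
\end{proposition}

\begin{proof} The bound \eqref{compar-0} is the case $W' = z$ of \eqref{contract}.

To prove \eqref{compar-1}, fix $x$, and choose a uniform index $j$ and an independent uniform sign $\eps$. Let $y$ and $y'$ be obtained from $x$ and $x^{(i)}$ respectively by replacing the $j^{\operatorname{th}}$ coordinate with $\eps$. Then $y$ has law $\mu_x$ and $y'$ has law $\mu_{x^{(i)}}$. If $j = i$ then $y' = y$, and otherwise $y' = y^{(i)}$. So \eqref{contract} gives
$$ |\partial_i f_{k+1}|(x) \leq \E\big( 1_{j \neq i} |\partial_i f_k|(y) \big).$$
The function $|\partial_i f_k|$ does not depend on the $i^{\operatorname{th}}$ coordinate, so on the event $j = i$ its value at $y$ equals its value at $x$. The right-hand side is thus
$$ P|\partial_i f_k|(x) - \frac1n |\partial_i f_k|(x) = Q|\partial_i f_k|(x).$$

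The bound \eqref{compar-2} follows from \eqref{compar-1} and Minkowski's inequality. Finally $Q|\nabla f_k| \leq P|\nabla f_k|$, and \eqref{compar-3} follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{corollary}[Asymptotics]\label{decay} We have $\Var(f_k) \to 0$ as $k \to \infty$, and hence
$$ \Var(f) \leq \liminf_{k \to \infty} \delta(f,f_k)^2.$$
\end{corollary}

\begin{proof} By \eqref{compar-2} we have $\|\nabla f_k\|_\infty \leq (1-1/n)^k \|\nabla f\|_\infty$. The diameter of the image of $f_k$ therefore tends to zero, and we conclude by \eqref{var-triangle}.
\end{proof}

\section{The heat flow on the cube II. Quantitative estimates}\label{quant-sec}

We begin with the substitute for \eqref{linear-lp}. One could bound $\delta(f,f_k)$ by adding up the distances travelled in each dyadic range of times, but this produces an $\ell^1$ sum over scales, and we need an $\ell^2$ sum to reach the endpoint. We therefore estimate the increments of the \emph{squared} distance to the initial map.

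\begin{proposition}[Littlewood-Paley inequality]\label{lp} For all $k \geq 0$ we have
\begin{equation}\label{lp-eq}
\delta(f,f_k)^2 \leq \frac{2}{n} \sum_{j=0}^{k-1} \sum_{i=1}^n \big\langle |\partial_i f|, |\partial_i f_j| \big\rangle.
\end{equation}
\end{proposition}

\begin{proof} Let $x$ be uniform, and given $x$ let $y$ have law $\mu_x$. The pairs $(x,y)$ and $(y,x)$ have the same law. Applying \eqref{variance} with $z = f(x)$ and $\nu = (f_j)_*\mu_x$, and averaging in $x$, we obtain
\begin{align*}
\delta(f,f_{j+1})^2 &\leq \E\, d(f(x),f_j(y))^2 \\
&= \frac12 \E \big( d(f(x),f_j(y))^2 + d(f(y),f_j(x))^2 \big).
\end{align*}
We now apply \eqref{reshetnyak} with $(u,u',v,v') = (f(x),f(y),f_j(x),f_j(y))$. This gives
$$ \delta(f,f_{j+1})^2 \leq \delta(f,f_j)^2 + \E \big( d(f(x),f(y))\, d(f_j(x),f_j(y)) \big).$$
For each $i$ we have $y = x^{(i)}$ with probability $1/2n$, and otherwise $y = x$. So the last term equals $\frac2n \sum_i \langle |\partial_i f|, |\partial_i f_j| \rangle$. Summing in $j$ gives the claim.
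\end{proof}

Next we show that the flow gains a derivative at the same rate as the linear heat equation. The proof is a discrete form of Bernstein's classical gradient estimate.

\begin{proposition}[Parabolic regularity]\label{regularity} For all $k \geq 0$ and $z \in X$ we have the pointwise bound
$$ |\nabla f_k|^2 \leq \frac{n}{k+1} P^{k+1} \big( d(f,z)^2 \big).$$
\end{proposition}

\begin{proof} Fix $x$ and $j$, and write $b := f_{j+1}(x)$. Then
\begin{align*}
\int d(b,f_j(y))^2\ d\mu_x(y) &= \frac{1}{2n} \sum_{i=1}^n \big( d(b,f_j(x))^2 + d(b,f_j(x^{(i)}))^2 \big) \\
&\geq \frac{1}{4n} \sum_{i=1}^n d(f_j(x),f_j(x^{(i)}))^2 = \frac1n |\nabla f_j|(x)^2.
\end{align*}
Setting $h_j := d(f_j,z)^2$, we conclude from \eqref{variance} that
$$ h_{j+1} + \frac1n |\nabla f_j|^2 \leq P h_j.$$
Iterating this, and discarding $h_{k+1} \geq 0$, we get
$$ \frac1n \sum_{j=0}^k P^{k-j} (|\nabla f_j|^2) \leq P^{k+1} h_0.$$
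By \eqref{compar-3}, each of the $k+1$ summands is at least $|\nabla f_k|^2$.
\end{proof}

Combining the two propositions, we can control a bounded map by the first moment of its gradient. This is in the spirit of Ledoux's semigroup proof of Buser's inequality \cite{ledoux}.

\begin{corollary}[Bounded maps]\label{bounded} Suppose that $f$ takes values in a closed ball of radius $\rho$. Then
\begin{equation}\label{short}
\delta(f,f_k)^2 \leq 4 \rho \sqrt{k/n}\ \E|\nabla f|
\end{equation}
for all $k \geq 0$, and
\begin{equation}\label{long}
\Var(f) \leq 6 \rho\, \E |\nabla f|.
\end{equation}
\end{corollary}

\begin{proof} By \eqref{lp-eq} and the Cauchy-Schwarz inequality in $i$,
$$ \delta(f,f_k)^2 \leq \frac2n \E|\nabla f| \sum_{j=0}^{k-1} \|\nabla f_j\|_\infty.$$
Proposition \ref{regularity}, applied at the centre of the ball, gives $\|\nabla f_j\|_\infty \leq \rho \sqrt{n/(j+1)}$. Since $\sum_{j<k} (j+1)^{-1/2} \leq 2\sqrt{k}$, we obtain \eqref{short}.

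For $j \geq n$ we instead use \eqref{compar-2}, which gives $\|\nabla f_j\|_\infty \leq (1-1/n)^{j-n} \rho$. Thus $\sum_{j \geq 0} \|\nabla f_j\|_\infty \leq 2n\rho + n\rho$, and \eqref{long} follows from Corollary \ref{decay}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-sec}

\subsection{The resolvent bound}

Iterating \eqref{compar-1} gives $|\partial_i f_j| \leq Q^j |\partial_i f|$. Inserting this into \eqref{lp-eq} and using Corollary \ref{decay}, we obtain
$$ \Var(f) \leq \frac2n \sum_{i=1}^n \sum_{j=0}^\infty \big\langle |\partial_i f|, Q^j |\partial_i f| \big\rangle.$$
By \eqref{neumann}, this is Theorem \ref{resolvent}. In the notation of Lemma \ref{scalar} it reads
\begin{equation}\label{var-r}
\Var(f) \leq 2 \sum_{i=1}^n R(|\partial_i f|).
\end{equation}
The bounds \eqref{l1l2} and \eqref{orlicz} now follow from parts (i) and (ii) of that lemma. This proves Theorem \ref{main}.

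\subsection{The examples}

We now prove Corollary \ref{examples}. Talagrand type passes to spaces that embed bi-Lipschitzly, so for (i) and (ii) it is enough to find an embedding into a Hadamard space.

The groups $\Gamma$ in (i) admit quasi-isometric embeddings $\phi$ into finite products of trees, by \cite{bds} and \cite{hume} respectively. Distinct elements of $\Gamma$ are at distance at least $1$. Hence $\gamma \mapsto (\phi(\gamma), 1_{\{\gamma\}})$ is a bi-Lipschitz embedding into the product of these trees with $\ell^2(\Gamma)$, which is a Hadamard space.

For (ii) we use the construction of \cite{gromov}, \cite{kondo}. Give each edge of $G$ the length $2\pi/g$. The resulting metric graph is CAT(1), so its Euclidean cone is a Hadamard space \cite[Theorem II.3.14]{bh}. On the unit sphere of the cone, two vertices $v,w$ are at distance
$$ 2 \sin \min( \pi d_G(v,w)/g, \pi/2 ),$$
which is comparable to $\min(d_G(v,w),g)/g$.

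For the other two parts, let $p_i := \P(|\partial_i f| \neq 0)$. By the Cauchy-Schwarz inequality $\|\partial_i f\|_1 \leq p_i^{1/2} \|\partial_i f\|_2$, and so \eqref{l1l2} implies
\begin{equation}\label{kkl}
\E\, d(f(x),f(y))^2 \lesssim \sum_{i=1}^n \frac{\|\partial_i f\|_2^2}{\log(e/p_i)}.
\end{equation}
Part (iv) follows by applying this to the composition of the quotient map with the embedding, scaled so that $\varrho \leq d \leq D\varrho$.

For (iii), let $F$ be the field. The extended Bruhat-Tits building of $GL_N(F((t)))$ is a Hadamard space \cite{parreau}. To a subspace $U \subset F^N$ we assign the vertex given by the lattice $U + tF[[t]]^N$. Any two subspaces $U,U'$ are spanned by subsets of a common basis of $F^N$. In the apartment of that basis, the coordinates of the two vertices differ by $\pm 1$ in $\dim U + \dim U' - 2\dim(U \cap U')$ places and agree in the others. If $U,U'$ are the graphs of two matrices $B,B'$, the squared distance is thus $2\rank(B-B')$. We apply \eqref{kkl} to the map sending $x$ to the vertex assigned to the graph of $A(x)$.

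\section{Proof of Theorem \ref{poincare}}\label{poincare-sec}

We may assume that $f$ is non-constant. Write
$$ a := \E|\nabla f|, \qquad m := \inf_{z \in X} \E\, d(f,z) > 0.$$
The main step is to show that $m \lesssim a$. The scalar inequality shows that $f$ is concentrated near a sphere, which allows us to reduce to the case of bounded maps.

Choose $z$ such that $\rho := \E\, d(f,z) \leq 2m$, and let $h := d(f,z)$. Then $|\nabla h| \leq |\nabla f|$, so \eqref{scalar-poincare} gives
$$ \E |h - \rho| \lesssim a.$$
Let $\tilde f$ be the composition of $f$ with the nearest point projection onto the closed ball of radius $\rho$ about $z$. We have $d(f,\tilde f) = \max(h-\rho,0)$ and $|\nabla \tilde f| \leq |\nabla f|$. Hence $\E\, d(f,\tilde f) \lesssim a$, while \eqref{long} gives $\Var(\tilde f) \leq 12 m a$. It follows that
$$ m \leq \E\, d(f,\tilde f) + \Var(\tilde f)^{1/2} \lesssim a + \sqrt{ma},$$
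and so $m \lesssim a$.

By \eqref{contract} we have $d(b,z) \leq \E\, d(f,z)$, and therefore
\begin{equation}\label{l1}
\E\, d(f,b) \leq 2 \E\, d(f,z) \leq 4m \lesssim \E |\nabla f|.
\end{equation}
This is the case $p=1$. For general $p$ we apply \eqref{scalar-poincare} to the function $d(f,b)$ to obtain
$$ \|d(f,b)\|_p \lesssim_p \E\, d(f,b) + \|\nabla f\|_p \lesssim \|\nabla f\|_p.$$
This proves Theorem \ref{poincare}.

\section{Proof of Theorem \ref{eldan}}\label{eldan-sec}

As in the scalar proofs of \cite{eklm}, \cite{iz}, the plan is to show that a very short heat flow already removes most of the variance. Let $b$ be the barycentre of the distribution of $f$, and write
$$ a := \E|\nabla f|, \qquad V := \Var(f) = \E\, d(f,b)^2, \qquad M := \sum_{i=1}^n \|\partial_i f\|_1^2.$$

\subsection{Preliminary reduction}

Set
$$ \Lambda_1 := \log(V/M), \qquad \Lambda_2 := \log(\rho^2/V).$$
Since $\log(\rho^2/M) = \Lambda_1+\Lambda_2$, it suffices by \eqref{long} to prove that
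\begin{equation}\label{goal}
\rho a \gtrsim V \sqrt{\Lambda}
\end{equation}
whenever $\Lambda \in \{\Lambda_1,\Lambda_2\}$ is at least $100$.

Suppose we know that $\Lambda \leq 2n$. Let $k := \lceil 16n/\Lambda \rceil$ and $s := k/n$, so that
\begin{equation}\label{s-range}
\frac{16}{\Lambda} \leq s \leq \frac{18}{\Lambda} \leq 1.
\end{equation}
Suppose we also know that
\begin{equation}\label{small}
\Var(f_k) \leq V/4.
\end{equation}
Then \eqref{var-triangle} and \eqref{short} give
$$ V/4 \leq \delta(f,f_k)^2 \leq 4 \rho \sqrt{s}\, a,$$
and \eqref{goal} follows. So it is enough to verify $\Lambda \leq 2n$ and \eqref{small}. For the former we will use the trivial bound
\begin{equation}\label{trivial}
\|g\|_2^2 \leq 2^n \|g\|_1^2.
\end{equation}

\subsection{The case of small influences}

Let $\Lambda = \Lambda_1$. From \eqref{var-r} and \eqref{trivial} we have $V \leq 2\sum_i \|\partial_i f\|_2^2 \leq 2^{n+1} M$, so $\Lambda \leq 2n$.

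Averaging Proposition \ref{regularity} over the cube with $z = b$ gives
$$ \sum_{i=1}^n \|\partial_i f_k\|_2^2 \leq V/s.$$
Meanwhile \eqref{compar-1} gives $\|\partial_i f_k\|_1 \leq \|\partial_i f\|_1$. As $s \leq 1$, it follows that
$$ \sum_{i=1}^n \|\partial_i f_k\|_1^2 \leq M \leq e^{-\Lambda} V/s.$$
We apply \eqref{var-r} to the map $f_k$, and then Lemma \ref{scalar}(iii) with $I = V/s$. By \eqref{s-range} we obtain
$$ \Var(f_k) \leq \frac{4V}{s\Lambda} \leq \frac{V}{4},$$
which is \eqref{small}.

\subsection{The case of small variance}

Now let $\Lambda = \Lambda_2$, so that $\rho = e^{\Lambda/2} \sqrt{V}$. Write $h := d(f,b)$, so that $\|h\|_2^2 = V$. If $\|h\|_1 \geq e^{-\Lambda/4} \sqrt{V}$, then \eqref{l1} gives
$$ \rho a \gtrsim \rho \|h\|_1 \geq e^{\Lambda/4} V,$$
which implies \eqref{goal} directly. We may therefore assume that
$$ \|h\|_1 \leq e^{-\Lambda/4} \|h\|_2.$$
By \eqref{trivial} this forces $\Lambda \leq 2n$.

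From \eqref{compar-0} we have $d(f_k,b) \leq P^k h$. The eigenvalues of $P^k$ obey $0 \leq (1-|S|/n)^k \leq e^{-s|S|}$, so \eqref{hyper} gives
$$ \Var(f_k) \leq \|P^k h\|_2^2 \leq \|e^{-sL} h\|_2^2 \leq \|h\|_p^2, \qquad p := 1+e^{-2s}.$$
For this $p$ the exponent in \eqref{holder} is $\theta = \tanh s \geq s/2$. Using \eqref{s-range} we conclude that
$$ \Var(f_k) \leq e^{-\theta\Lambda/2} V \leq e^{-4} V.$$
This gives \eqref{small}, and completes the proof of Theorem \ref{eldan}.

\begin{thebibliography}{99}

\bibitem{beckner} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975).

\bibitem{bonami} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970).

\bibitem{bh} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{bds} S. Buyalo, A. Dranishnikov, V. Schroeder, \emph{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. \textbf{169} (2007).

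\bibitem{ce} D. Cordero-Erausquin, A. Eskenazis, \emph{Talagrand's influence inequality revisited}, Anal. PDE \textbf{16} (2023).

\bibitem{cl} D. Cordero-Erausquin, M. Ledoux, \emph{Hypercontractive measures, Talagrand's inequality, and influences}, in Geometric aspects of functional analysis, Lecture Notes in Math. \textbf{2050}, Springer, 2012.

\bibitem{eells} J. Eells, J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem{eg} R. Eldan, R. Gross, \emph{Concentration on the Boolean hypercube via pathwise stochastic analysis}, Invent. Math. \textbf{230} (2022).

\bibitem{eklm} R. Eldan, G. Kindler, N. Lifshitz, D. Minzer, \emph{Isoperimetric inequalities made simpler}, arXiv preprint, 2022.

\bibitem{enflo} P. Enflo, \emph{On the nonexistence of uniform homeomorphisms between $L_p$-spaces}, Ark. Mat. \textbf{8} (1969).

\bibitem{emn} A. Eskenazis, M. Mendel, A. Naor, \emph{Nonpositive curvature is not coarsely universal}, Invent. Math. \textbf{217} (2019).

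\bibitem{fs} D. Falik, A. Samorodnitsky, \emph{Edge-isoperimetric inequalities and influences}, Combin. Probab. Comput. \textbf{16} (2007).

\bibitem{gromov} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem{hume} D. Hume, \emph{Embedding mapping class groups into a finite product of trees}, Groups Geom. Dyn. \textbf{11} (2017).

\bibitem{ivv} P. Ivanisvili, R. van Handel, A. Volberg, \emph{Rademacher type and Enflo type coincide}, Ann. of Math. \textbf{192} (2020).

\bibitem{iz} P. Ivanisvili, H. Zhang, \emph{On the Eldan-Gross inequality}, arXiv preprint, 2024.

\bibitem{jost} J. Jost, \emph{Equilibrium maps between metric spaces}, Calc. Var. Partial Differential Equations \textbf{2} (1994).

\bibitem{kkl} J. Kahn, G. Kalai, N. Linial, \emph{The influence of variables on Boolean functions}, Proc. 29th FOCS, 1988.

\bibitem{kondo} T. Kondo, \emph{CAT(0) spaces and expanders}, Math. Z. \textbf{271} (2012).

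\bibitem{ledoux} M. Ledoux, \emph{A simple analytic proof of an inequality by P. Buser}, Proc. Amer. Math. Soc. \textbf{121} (1994).

\bibitem{mn} M. Mendel, A. Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. \textbf{164} (2015).

\bibitem{ohta} S. Ohta, \emph{Markov type of Alexandrov spaces of non-negative curvature}, Mathematika \textbf{55} (2009).

\bibitem{parreau} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. \textbf{262} (2000).

\bibitem{sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. \textbf{338} (2003).

\bibitem{sturm-semigroup} K.-T. Sturm, \emph{A semigroup approach to harmonic maps}, Potential Anal. \textbf{23} (2005).

\bibitem{tal93} M. Talagrand, \emph{Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem}, Geom. Funct. Anal. \textbf{3} (1993).

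\bibitem{tal94} M. Talagrand, \emph{On Russo's approximate zero-one law}, Ann. Probab. \textbf{22} (1994).

\bibitem{tal97} M. Talagrand, \emph{On boundaries and influences}, Combinatorica \textbf{17} (1997).

\bibitem{tao} T. Tao, \emph{Global regularity of wave maps IV. Absence of stationary or self-similar solutions in the energy class}, arXiv preprint, 2008.

\bibitem{wang} M.-T. Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. \textbf{50} (1998).

\end{thebibliography}

\end{document}
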